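\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dist}{\operatorname{dist}}

\title{Domain wall roughening beyond the exponent $2/3$\\ at the depinning transition in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The roughness of a domain wall driven to rest in a three dimensional random medium is studied rigorously within the quenched Edwards--Wilkinson equation. Its height fluctuations on scale $L$ are shown not to be bounded by any multiple of $L^{2/3}$. If they scale as $L^\alpha$, with or without slowly varying corrections, then $\alpha>2/3$. This disproves the formula $\alpha=(5-d)/3$ in $d=2+1$ at every strength of the disorder.
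\end{abstract}

\section{Introduction}

An interface in a medium with quenched disorder stays pinned until the force driving it reaches a threshold, and at the threshold it is rough. The standard description of a magnetic domain wall in this situation \cite{BA} is the quenched Edwards--Wilkinson (EW) equation
\begin{equation}
\partial_\tau u=\Delta u+F+\eta(x,u(x,\tau)),
\label{ew}
\end{equation}
where $u$ is the height of the wall, $F$ the driving force and $\eta$ a random force. The roughness exponent $\alpha$ describes the growth of height fluctuations with the lateral size.

Nattermann et al.\ \cite{NSTL} found $\alpha=(5-d)/3$ to first order in $5-d$, where $d$ is the dimension of the medium. This is the equilibrium value of Grinstein and Ma \cite{GM}, and Narayan and Fisher \cite{NF} argued that it is exact. Jost and Usadel \cite{JU} measured $\alpha=0.68\pm0.01$ in a soft-spin magnet with $d=3$. They read their data as support for a scaling analysis of Eq.~(\ref{ew}) giving $\alpha=(5-d)/3$ and a dynamic exponent $z=2$, and they left open the disagreement with Leschhorn's $0.75\pm0.02$ \cite{Le}.

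Later work favours the larger value. A correction appears at two loops \cite{LWC}, simulations by Rosso et al.\ give $0.753(2)$ \cite{RHK}, and Semeikin and Wiese obtain $0.752(1)$ from a resummed three-loop series \cite{SW}. None of this is a proof. The rigorous literature deals with the existence of the pinned and moving phases (see \cite{DDS,BT,DS} and the survey in \cite{FI}). For the \emph{ground state} of a wall in a Brownian potential, Dembin et al.\ \cite{DEP} proved the exponent $2/3$. We know of no proof that the driven wall in $d=2+1$ is rougher.

The present paper gives one. The starting point is the observation \cite{NF} that the inequality of Chayes et al.\ \cite{CCFS}, together with the tilt symmetry of Eq.~(\ref{ew}), leads to $\alpha\ge2/3$. We show that this inequality loses a constant factor on a positive fraction of all length scales. The reason is hysteresis. A wall arriving from behind jumps across a weak region, so the medium around a point where it rests is biased. The entropy of this bias adds up over the scales and yields a power of $L$.

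Some tools are borrowed. Martingale lower bounds on a variance go back to Newman and Piza \cite{NP} among others, and sharpening them by a good order of exploration is familiar from percolation \cite{SS}. The regularity estimates adapt the compactness and rescaling methods of Avellaneda and Lin \cite{AL} and Simon \cite{Si}.

\section{Model}

We take $x\in\Z^2$, real heights, and $\Delta u(x)=\sum_{y\sim x}(u(y)-u(x))$. The random force is
\[
\eta(x,h)=\int\chi(h-s)\,d\omega_x(s).
\]
Here the $\omega_x$, called columns, are independent two-sided Brownian motions. The kernel $\chi\ge0$ is smooth and supported in $[-1,1]$, and $p=\int\chi>0$ is arbitrary. Since the covariance of $\eta$ is nonnegative, increasing events are positively correlated \cite{Pi}.

We write $|x|$ for the maximum norm and $B_r=\{x:|x|<r\}$. For finite $V$, $\bar V$ is the set of sites within distance one of $V$, $\partial V=\bar V\setminus V$, and $H_Vg$ is the discrete harmonic extension of $g$ from $\partial V$. Standard estimates for random walks and discrete harmonic functions \cite{LL} are used freely.

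A function $u$ is \emph{pinned} at $x$ if $\Delta u(x)+F+\eta(x,u(x))\le0$. The minimum of two pinned functions is pinned. Since $\eta(x,h)=o(|h|)$, functions pinned on $V$ and equal to $g$ on $\partial V$ exist and are bounded below. Hence there is a smallest one, $U^{V,g}$. It is a stationary solution of Eq.~(\ref{ew}), and by the no-passing rule \cite{Mi} every solution started below it converges to it. We call $u$ a \emph{wall on $V$} if $u=U^{V,u}$. Three properties follow from the definition.

\begin{itemize}
\item \emph{Comparison.} $U^{V,g}$ increases with $g$, $F$ and $\eta$. It lies below every pinned function that is at least $g$ on $\partial V$.
\item \emph{Restriction.} A wall on $V$ is a wall on every subset of $V$.
\item \emph{Tilt symmetry.} Let $\varphi$ be deterministic, and let $U$ be the wall with boundary values $\varphi$ and force $F-\Delta\varphi(x)$. Then $U-\varphi$ has the law of $U^{V,0}$, because $\eta(x,\cdot+\varphi(x))$ has the law of $\eta$. In particular $U^{V,g}-H_Vg$ has the law of $U^{V,0}$.
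\end{itemize}

\section{Results}

Let $U_L=U^{B_L,0}$ be the wall clamped on the boundary of a square, and let $X_L=U_L(0)$. We measure the roughness by
\[
w(L)=(\operatorname{Var}X_L)^{1/2}.
\]
Let $t_L\asymp L^2$ be the central value of the solution of $-\Delta t=1$ in $B_L$ with zero boundary values. By tilt symmetry, changing $F$ only translates the law of $X_L$, and $\E X_L=(F-F_L)t_L$ for some number $F_L$. Thus $w(L)$ does not depend on $F$, and it equals the roughness at the threshold, where the wall is flat on average.

\begin{theorem}
\begin{enumerate}
\item[(a)] $\limsup_{L\to\infty}w(L)/L^{2/3}=\infty$.
\item[(b)] If $w(L)\asymp L^\alpha s(L)$ with $s$ slowly varying, for instance a constant or a power of $\log L$, then $\alpha>2/3$.
\item[(c)] More generally, suppose that for some $\gamma<1$ and $C<\infty$
\begin{equation}
w(L)\le C(L/\ell)^\gamma w(\ell)\qquad(1\le\ell\le L).
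\label{hyp}
\end{equation}
Then $\limsup_{L\to\infty}\log w(L)/\log L>2/3$.
\end{enumerate}
\end{theorem}

We call a function $W\ge w$ on $[1,\infty)$ a \emph{gauge} if, for some $\gamma<1$,
\begin{equation}
(L/\ell)^{1/3}\le W(L)/W(\ell)\le C(L/\ell)^\gamma\qquad(1\le \ell\le L).
\label{gauge}
\end{equation}
The lemmas below assume that a gauge is given. Note that $W\ge w(1)>0$. Constants $c,C$ may depend on $\chi$ and on the constants in Eq.~(\ref{gauge}). Those in Lemmas 1 and 2 do not change when $W$ is multiplied by a factor larger than one.

\paragraph{Harmonic approximation.}
We first show that all walls are nearly harmonic at amplitudes much larger than $W$. The statement must hold for all boundary values at once, since the boundary values on a subdomain depend on the medium inside it. For now let $F$ and $R$ satisfy
\begin{equation}
\E|X_r|\le W(r)\qquad(r\le R).
\label{mean}
\end{equation}
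For a rectangle $S$ with $\operatorname{diam}\bar S\le\ell\le2R$, let $\mathcal C(S,\ell,a,M)$ be the class of functions on $\bar S$ with $|u-a|\le M$ and $|u(x)-u(y)|\le M(|x-y|/\ell)^{1/4}$.

\begin{lemma}
Let $\theta>0$ and $n\ge1$. Except with probability $C_{\theta,n}(W(\ell)/M)^n$, every wall $u\in\mathcal C(S,\ell,a,M)$ satisfies $|u-H_Su|\le\theta M$.
\end{lemma}

\begin{proof}
We may assume that $M/W(\ell)$ is large. For bounded $\ell$ the claim follows from $|\Delta u|\le|F|+|\eta|$ and the Gaussian tail of $\max_{|h-a|\le M}|\eta(x,h)|$, since Eq.~(\ref{mean}) gives $|F|\le CW(1)$.

For large $\ell$ put $r=\lfloor\varepsilon\ell\rfloor$ with $\varepsilon$ small, and define the defect
\[
e(y)=u(y)-(H_{y+B_r}u)(y).
\]
Then $|e|\le\varepsilon^{1/4}M$. Consider the chain that jumps from $y$ to the point where simple random walk leaves $y+B_r$, and stops when $y+B_r\not\subset S$. Let $\Gamma(x,y)$ be the mean number of jumps from $y$ when it starts at $x$. Telescoping along the chain gives
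\begin{equation}
u(x)-H_Su(x)=\sum_y\Gamma(x,y)e(y)+O(\varepsilon^{1/4}M).
\label{rep}
\end{equation}
The error is the value of $u-H_Su$ at the stopping point. It has the stated size because a walk started within $r$ of a side of $S$ exits at distance at least $s$ with probability at most $Cr/s$. Each jump takes the walk a mean time of order $r^2$. So $\Gamma(x,\cdot)$ has total mass at most $C\varepsilon^{-2}$, and mass at most $C\log(1/\varepsilon)$ on each $r\times r$ block.

Given $\delta>0$, choose $C_\delta$ deterministic functions $\varphi$ such that every member of $\mathcal C$ is within $\delta M$ of one of them. If $|u-\varphi|\le\delta M$, restriction and comparison give
\begin{equation}
Z^-_\varphi(y)-2\delta M\le e(y)\le Z^+_\varphi(y)+2\delta M,
\label{bracket}
\end{equation}
where $Z_\varphi^\pm(y)$ is the value at $y$ of $U^{y+B_r,\varphi\pm\delta M}-H_{y+B_r}(\varphi\pm\delta M)$. By tilt symmetry it has the law of $X_r$.

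Fix $\varphi$ and a point $x$ in a grid of mesh $r$. Call a block bad if the sum of $\Gamma(x,y)(|Z^+_\varphi(y)|+|Z^-_\varphi(y)|)$ over it exceeds $\delta M$. By Markov's inequality this has probability at most $C_{\varepsilon,\delta}W(\ell)/M$. The blocks split into nine classes of independent ones. So, except with probability $C(W(\ell)/M)^n$, at most $9n$ blocks are bad for each $\varphi$ and $x$. The sum in Eq.~(\ref{rep}) is then at most
\[
CM\bigl(\delta\varepsilon^{-2}+n\varepsilon^{1/4}\log(1/\varepsilon)\bigr).
\]
The boundary estimate above and the maximum principle show that $H_Su$ has the same H\"older bound as $u$, up to a constant. The estimate therefore extends from the grid to all $x$. Choose $\varepsilon$ and then $\delta$ small.
\end{proof}

On $\bar B_R$ put $\|u\|=\max_{x\ne y}|u(x)-u(y)|(R/|x-y|)^{1/4}$. Note that $\max|U_R|\le\|U_R\|$.

\begin{lemma}
(i) $\Pb(\|U_R\|>M)\le C_n(W(R)/M)^n$.

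(ii) Let $R$ be even and $a$ fixed. Except with probability $C_{\theta,n}(W(R)/M)^n$, every wall on $B_R$ with $|u-a|\le M$ on $\bar B_R$ is within $\theta M$ of a harmonic function on $B_{R/2}$.
\end{lemma}

\begin{proof}
In (i) take $a=0$. For powers of two $N\ge M$ and $8\le\ell\le2R$ put $N_\ell=N(\ell/R)^{1/4}$. Apply Lemma 1 with a tolerance $\theta_0$ to all classes $\mathcal C(S,\ell,a',4N_\ell)$ with
\[
S=(x+B_{\ell/2})\cap B_R,\quad x\in\tfrac\ell8\Z^2,\qquad a'\in a+N_\ell\Z,\quad|a'-a|\le4N,
\]
and also with $S=B_R$ and $\ell=2R$. By Eq.~(\ref{gauge}), for $n\ge28$ the total probability of failure is at most
\[
C\sum_{N,\ell}(R/\ell)^{9/4}(\ell/R)^{n/12}(W(R)/N)^n\le C(W(R)/M)^n.
\]

Suppose nothing fails. Let $u$ be a wall on such an $S$, with $|u-a|\le N$ and H\"older constant at most $2NR^{-1/4}$. Let $x,y$ lie within $\ell/4$ of the centre, with $s=|x-y|$ and $bs\le\ell\le2bs$. If $\bar S$ meets $\partial B_R$, assume that $u=0$ there. The gradient estimate for $H_Su$, with odd reflection at $\partial B_R$, gives
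\begin{equation}
|u(x)-u(y)|\le C(b^{-1}+\theta_0)N_\ell\le\tfrac14N(s/R)^{1/4}
\label{improve}
\end{equation}
for a large absolute constant $b$ and small $\theta_0$.

(i) Suppose $\|U_R\|>M$. Take $N$ with $N/2<\|U_R\|\le N$, and let $x,y$ attain the norm. If $bs\le R$, this contradicts Eq.~(\ref{improve}). If $bs>R$, the choice $S=B_R$ gives $|U_R|\le C\theta_0N$, which is again a contradiction for small $\theta_0$.

(ii) Let $d$ be the distance from $\{x,y\}$ to $\partial B_R$. Let $x,y$ attain the maximum $[u]$ of $|u(x)-u(y)|(d/s)^{1/4}$. If $[u]\ge M$ and $4bs\le d$, take $N$ with $N/2<[u](R/d)^{1/4}\le N$. Then $\bar S$ stays at distance at least $d/2$ from $\partial B_R$, so Eq.~(\ref{improve}) applies and gives a contradiction. In the remaining cases $[u]\le2(4b)^{1/4}M$. Now apply Lemma 1 to $B_{R/2}$.
\end{proof}

\paragraph{The threshold and the value $2/3$.}

\begin{lemma}
There is $F_c$ such that $|F_r-F_c|\le CW(r)/r^2$ for all $r$.
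\end{lemma}

\begin{proof}
Let $A=1+\max_{r\le R\le L}r^2|F_r-F_R|/W(r)$. It suffices to bound $A$ uniformly in $L$. Fix $R\le L$ and take $F=F_R$. Then $\E X_R=0$, and Eq.~(\ref{mean}) holds with $CAW$ in place of $W$.

Let $r\asymp\varepsilon R$, and let $e$ be the defect of $U_R$. On the event $\|U_R\|\le\lambda AW(R)$ use Eq.~(\ref{bracket}) and $\E|Z^\pm_\varphi-\E X_r|\le w(r)$. Off this event use Lemma 2(i). This gives
\[
\E|e(y)-\E X_r|\le(C\delta\lambda A+C_\delta+CA/\lambda)W(R).
\]
Choose $\lambda=\varepsilon^{-9/4}$ and $\delta=\lambda^{-2}$. Take expectations in Eq.~(\ref{rep}) at $x=0$. The error there is $O(\varepsilon^{1/4}\|U_R\|)$, and $t_r\sum_y\Gamma(0,y)\asymp R^2$. We obtain
\[
|F_R-F_r|\le(C\varepsilon^{1/4}A+C_\varepsilon)W(R)/R^2.
\]
Using the same $r$ twice, this bound also holds for $|F_R-F_{R'}|$ when $R\le R'\le\min(2R,L)$. Bounded $R$ are absorbed in $C_\varepsilon$. Since $W(R)/R^2$ decays geometrically along doublings of $R$, summation gives $A\le C\varepsilon^{1/4}A+C_\varepsilon$. Take $\varepsilon$ small.
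\end{proof}

The clamped wall thus advances by order $L^2$ for $F>F_c$ and lags by order $L^2$ for $F<F_c$. \emph{From now on $F=F_c$}, and $W$ is multiplied by a constant so that Eq.~(\ref{mean}) holds for all $R$. The next lemma is the Chayes bound.

\begin{lemma}
$w(L)^2W(L)\ge cL^2$. In particular $W(L)\ge cL^{2/3}$.
\end{lemma}

\begin{proof}
Take any $\delta$ with $8w(L)<\delta t_L\le9W(L)$. By tilt symmetry and Chebyshev's inequality, the laws of $X_L$ at forces $F_c$ and $F_c+\delta$ are at total variation distance at least $7/8$. For a large constant $K$, both walls lie in the slab $|h|\le KW(L)$ with probability at least $9/10$.

Give $\omega_x$, $x\in B_L$, the drift $\delta/p$ on $|s|\le KW(L)+1$. This raises $\eta$ by at most $\delta$, and by exactly $\delta$ in the slab. The new wall lies between the two previous ones. When these are in the slab, it is pinned at force $F_c+\delta$ in the original medium, so it equals the upper one. The drift therefore changes the law by at least $3/4$ in total variation. Its relative entropy is at most $C\delta^2L^2W(L)$, so $\delta^2L^2W(L)\ge c$ by Pinsker's inequality.
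\end{proof}

\paragraph{Weak regions.}
Fix $c_0>0$. Call a power of two $\ell$ a \emph{contact scale} if $w(r)\ge c_0W(\ell)$ for some $r\in[\ell,2\ell]$.

\begin{lemma}
There is $c_1>0$ such that every large contact scale $\ell$ admits $r\in[c_1\ell,2\ell]$ with
$\Pb\bigl(U_r\ge3c_1W(\ell)\text{ on }B_{c_1\ell}\bigr)\ge c_1$.
\end{lemma}

\begin{proof}
By Lemma 2(i) it suffices to find $r\in[c\ell,2\ell]$ with $\Pb(X_r\ge cW(\ell))\ge c$. Suppose this is impossible. Then along a sequence of contact scales, the positive part of $X_r/W(\ell)$ tends to zero in probability whenever $r\le2\ell$ and $r/\ell$ stays away from zero.

Let $r_0\in[\ell,2\ell]$ have $w(r_0)\ge c_0W(\ell)$. Lemma 2(i) bounds the fourth moment, so the Paley--Zygmund inequality gives $\Pb(|X_{r_0}|\ge cW(\ell))\ge c$. This deviation must be negative. Hence, for some $c_2>0$,
\begin{equation}
\Pb\bigl(U_{r_0}\le-3c_2W(\ell)\text{ on }B_{c_2\ell}\bigr)\ge c_2.
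\label{strong}
\end{equation}

Fix a large integer $b$ and interpolate $v(x)=U_{b\ell}(\ell x)/W(\ell)$ on $[-b,b]^2$. These functions are tight in the uniform norm, and $|v|\le b$ with probability at least $3/4$ because $\gamma<1$. By Eq.~(\ref{bracket}), every limit is at most its harmonic average over each small square, so it is subharmonic.

Put $\varphi(x)=8\|x\|_2^2/b$ and $s=\log b$. For $y\in5\Z^2$ and $t'\in c_2\Z$, consider the wall on $\ell y+B_{r_0}$ with boundary values $W(\ell)(\varphi(\cdot/\ell)+t')$. Call $(y,t')$ strong if this wall lies at least $3c_2W(\ell)$ below their harmonic extension on $\ell y+B_{c_2\ell}$. For fixed $t'$ these events are independent, and by Eq.~(\ref{strong}) each has probability at least $c_2$. So, except with probability $Cb^3e^{-cs^2}$, each disc of radius $s$ in $[-b,b]^2$ contains a strong $y$ for each $|t'|\le b+1$.

Suppose this holds and $|v|\le b$. Let $v-\varphi$ attain its maximum $t$ at $x_0$. Then $|t|\le b$ and $\|x_0\|_2\le b/2$. Take $t'\in[t,t+c_2]$ and a strong $y$ within distance $s$ of $x_0$. The harmonic extension of $\varphi$ on the square around $y$ exceeds $\varphi$ by at most $C/b$. Comparison therefore gives $v\le\varphi+t-c_2$ on a square of radius $c_2$ around $y$.

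Since $v\le\varphi+t$ everywhere, the mean of $v$ over the disc of radius $2s$ around $x_0$ is at most $v(x_0)+Cs^2/b-c/s^2$. For large $b$ this happens with probability at least $1/2$ and contradicts the subharmonicity of the limits.
\end{proof}

For a power of two $\ell$ let $x_\Sigma=(\ell,0)$, $\Sigma=x_\Sigma+B_{\ell/4}$ and $\Sigma^+=x_\Sigma+B_{\ell/2}$. Given $\Lambda\ge1$, let $D$ be the power of two in $[\Lambda W(\ell),2\Lambda W(\ell))$. The next event says that the medium over $\Sigma$ is weak above height $-D$.

\begin{itemize}
\item[(E1)] Every function that is pinned on $\Sigma$ and at least $-D$ on $\bar\Sigma$ is at least $D$ on the disc $\|x-x_\Sigma\|_2\le\ell/16$.
\end{itemize}

It is increasing, and it depends only on $\eta(x,h)$ for $x\in\Sigma$ and $h\ge-D$.

\begin{lemma}
For each $\Lambda$ there are $q>0$ and a power of two $b$ such that (E1) has probability at least $q$ whenever $\ell_0=\ell/b$ is a large contact scale.
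\end{lemma}

\begin{proof}
Take $r$ from Lemma 5 for $\ell_0$. Put $a=c_1W(\ell_0)$ and $\varphi(x)=-256D\|x-x_\Sigma\|_2^2/\ell^2$. For large $b$,
\[
H_{y+B_r}\varphi\ge\varphi-C\Lambda b^{\gamma-2}W(\ell_0)\ge\varphi-a.
\]
Let $y$ range over a grid of mesh $\lfloor c_1\ell_0\rfloor$ in $\Sigma$, and let $t'\in a\Z\cap[-2D,2D]$. By tilt symmetry each event
\[
U^{y+B_r,\varphi+t'}\ge\varphi+t'+2a\quad\text{on }y+B_{c_1\ell_0}
\]
has probability at least $c_1$. These events are increasing and their number is bounded. So all of them hold with probability at least some $q>0$.

Suppose they hold and $u$ violates (E1). Let $u-\varphi$ attain its minimum $t$ over $\bar\Sigma$ at $x_0$. Then $-D\le t<2D$ and $-\varphi(x_0)<3D$, so $|x_0-x_\Sigma|<\ell/8$. Choose $t'\in[t-a,t]$ and $y$ with $x_0\in y+B_{c_1\ell_0}$. Comparison on $y+B_r\subset\Sigma$ gives $u(x_0)\ge\varphi(x_0)+t+a$, a contradiction.
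\end{proof}

\paragraph{Heights at which no wall rests.}
We now show that (E1), in an otherwise typical medium, prevents a wall from resting near height $0$ at the origin. Fix $\gamma'\in(\gamma,1)$. For $x\notin\bar\Sigma\cup\{0\}$ let $d(x)=\dist(x,\bar\Sigma\cup\{0\})$ and
\[
\psi(x)=\max\Bigl\{\Bigl(\frac{|x|}\ell\Bigr)^{1/4},\Bigl(\frac{|x|}\ell\Bigr)^{\gamma'}\Bigr\}\,
\max\Bigl\{1,\Bigl(\frac\ell{\dist(x,\bar\Sigma)}\Bigr)^2\Bigr\}.
\]

Let $1/\theta$ be an integer. Amplitudes $M$ are powers of two from here on. A square $x+B_R$ is \emph{regular at amplitude $M$} if it satisfies the conclusion of Lemma 2(ii) with $a=0$. It is a \emph{test square} if $R\ge8$ is a power of two, $x\in\frac R8\Z^2$ and $2R\le d(x)\le8R$. A test square is \emph{good} if it is regular at all $M\ge D\psi(x)$. On a test square $\psi$ varies by a bounded factor, and every site with $d\ge32$ lies within $R/8$ of the centre of one.

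Fix an enumeration $(S_i,\varphi_i)$ of the pairs consisting of a square with rational centre and radius inside $(1,0)+(-\frac12,\frac12)^2$ and a polynomial with rational coefficients. Write $\ell S_i$ for the lattice square obtained by dilating and rounding. For a number $\rho\le\theta$, consider three more events.

\begin{itemize}
\item[(E2)] All test squares in $B_{L'}$ are good.
\item[(E3)] For $i\le1/\theta$, $M\ge D$ and $g=M\varphi_i(\cdot/\ell)$, one has $U^{\ell S_i,g}\ge H_{\ell S_i}g-\theta M$.
\item[(E4)] For each $M\ge D$ there is a function $V\ge-4M$ on $\bar B_{\ell/\theta}$, pinned on $B_{\ell/\theta}\setminus B_{\rho\ell}$, with $V\ge3M/2$ on $B_{\rho\ell}$ and $V\le-3M/2$ for $|x|\ge\ell/2$.
\end{itemize}

\begin{lemma}
There is $\theta>0$, depending only on $\gamma'$, with the following property. If $\ell\ge1/\theta$, $L'\ge\ell/\theta$ and (E1)--(E4) hold, then no wall $u$ on $B_{L'}$ satisfies
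\begin{equation}
|u(0)|+\max|\Delta u|\le\theta D\ell^{-1/4},\qquad\max|u|\le\theta D(L'/\ell)^{\gamma'}.
\label{pass}
\end{equation}
\end{lemma}

\begin{proof}
The statement is deterministic. Suppose there is a sequence of counterexamples with $\theta\to0$; we pass to subsequences freely. Let $M\ge D$ be the smallest power of two such that
\[
|u|\le M\psi\ \text{ off }\bar\Sigma\cup\{0\},\qquad u\ge-M\ \text{ on }\Sigma^+.
\]

\emph{The limit at scale $\ell$.} Consider $u(\ell x)/M$, keeping the names $\Sigma,\Sigma^+$ for the rescaled squares. By (E2), away from $\bar\Sigma\cup\{0\}$ these functions are locally within $o(1)$ of bounded discrete harmonic functions. They therefore converge there, locally uniformly, to a harmonic function $v$. We have $|v|\le C|x|^{1/4}$ near the origin, so $v$ extends harmonically with $v(0)=0$. At infinity $|v|\le|x|^{\gamma'}$.

On $\Sigma^+$ define $v(x)$ as the lower limit of $u(\ell x')/M$, taken along the sequence and as $x'\to x$. This agrees with the previous definition outside $\bar\Sigma$, and it is lower semicontinuous and at least $-1$. If $\varphi_i<v$ on $\partial S_i$, then comparison and (E3) show that $v$ lies above the harmonic extension of $\varphi_i$ in $S_i$. Hence $v$ is superharmonic in the plane. By the Riesz representation and Liouville's theorem,
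\[
v(x)=\mathrm{const}-\int\log\|x-x'\|_2\,d\mu(x')
\]
for a finite measure $\mu\ge0$ on $\bar\Sigma$.

\emph{The limit vanishes.} If $\mu\ne0$, then $v\to-\infty$ at infinity. So for some fixed integer $K\ge2$, eventually $u<-4M$ on $\partial B_{K\ell}$. Also $u\le M$ on $B_{\rho\ell}$. With $V$ from (E4), the function $\min(u,V)$ equals $u$ on both of these sets, and it is therefore pinned on all of $B_{K\ell}$. At $(-\ell,0)$ we have $\psi=1$ and $V<-M\le u$. This contradicts the fact that $u$ is a wall on $B_{K\ell}$. Thus $\mu=0$ and $v\equiv0$.

\emph{The amplitude cannot come from another scale.} If $M=D$, then (E1) gives $v\ge1$ near the centre of $\Sigma$. So $M>D$, and one of the two conditions defining $M$ fails for $M/2$. Since $v\equiv0$, it is the first one: there is $x_*$ with $|u(x_*)|>M\psi(x_*)/2$. By Eq.~(\ref{pass}), $|x_*|/L'\to0$. Again since $v\equiv0$, we may assume that $x_*/\ell$ tends to $0$, to $\infty$ or to $\bar\Sigma$.

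Rescale lengths by $d(x_*)$ and heights by $M\psi(x_*)$. If $d(x_*)\to\infty$, (E2) yields a nonzero harmonic limit $\tilde v$.

In the first two cases $\tilde v$ lives on the punctured plane and is bounded by $C|x|^{1/4}$ or by $C|x|^{\gamma'}$. It therefore vanishes, a contradiction.

In the third case, restrict $\tilde v$ to the half-plane beyond a side of $\Sigma$ at which the distance from $x_*$ is attained. There $\tilde v\ge0$, because $u\ge-M$ on $\Sigma^+$ and $\psi(x_*)\to\infty$. Moreover $\tilde v\le Cs^{-2}$ at distance $s$ from the edge. But a positive harmonic function on a half-plane decays no faster than $1/s$ along a normal.

If $d(x_*)$ stays bounded, we are in the first or third case and $M\psi(x_*)\ge D\ell^{-1/4}$. By Eq.~(\ref{pass}) the limit is then discrete harmonic. In the first case it is harmonic on all of $\Z^2$ and zero at the origin. The same two contradictions hold on the lattice.
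\end{proof}

Fix this $\theta$ and write $\ell=2^j$. A test square has \emph{level} $i$ if its centre satisfies $2^i\le|x|<2^{i+1}$. Let $E_j$ be the event that (E1), (E3) and (E4) hold and that all test squares with $|i-j|\le m$ are good.

\begin{lemma}
There is $\rho>0$ such that, for large $\Lambda$ and with $b,q$ from Lemma 6, $\Pb(E_j)\ge q/2$ for all $m$ whenever $2^j/b$ is a large contact scale. If $2^{-m}\le\rho$, then $E_j$ depends only on the columns in
\[
A_j=\{x:2^{j-m-1}\le|x|\le2^{j+m+2}\}.
\]
\end{lemma}

\begin{proof}
By Lemma 2(ii), a test square fails to be good with probability at most $CW(R)/(D\psi(x))$. Put $\sigma=\min(1/12,\gamma'-\gamma)$. Near the origin and at large distances there are boundedly many test squares of size $2^{\mp k}\ell$, and each contributes at most $C2^{-\sigma k}/\Lambda$. Near $\Sigma$ there are at most $C2^k$ of size $2^{-k}\ell$, and each contributes at most $C4^{-k}/\Lambda$. The total is at most $C/\Lambda$. By tilt symmetry and Lemma 2(i), (E3) also fails with probability at most $C/\Lambda$.

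For (E4), let $G$ be the Green function of $B_{\ell/\theta}$ with pole $0$, and let $G_*=\max_{|x|\ge\ell/2}G$. Because $G$ diverges logarithmically, there is $\rho\le\theta$ with $G\ge5G_*$ on $B_{\rho\ell}$ for large $\ell$. The function $\varphi=M\min(2,-3+G/G_*)$ is superharmonic. So the wall $V$ with boundary values $\varphi$ and force $F_c-\Delta\varphi$ is pinned at force $F_c$. It satisfies $|V-\varphi|\le M/2$ except with probability $CW(\ell)/M$. Summing over $M$ gives $C/\Lambda$ again.

These three bounds persist after conditioning on (E1). The test squares avoid $\Sigma$. Over $\Sigma$, (E4) involves only heights at most $-3D/2<-D-2$, so it is independent of (E1). Finally (E3) is increasing, so it is positively correlated with (E1). Hence $\Pb(E_j)\ge q(1-C/\Lambda)$. The last assertion is read off from the definitions.
\end{proof}

\paragraph{The gain in the variance.}
We now prove (c). Assume Eq.~(\ref{hyp}), where we may take $\gamma>1/3$. Then
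\[
W(L)=C\max_{r\le L}w(r)(L/r)^{1/3}
\]
is a gauge. For suitable $c_0$, either $W(2\ell)=2^{1/3}W(\ell)$ or $\ell$ is a contact scale. The ratio $W(2\ell)/W(\ell)$ is bounded, and $W(L)\ge cL^{2/3}$ by Lemma 4. So the contact scales have positive lower density among the powers of two. Hence, for some $\varepsilon_0>0$ and all large $L$, the set
\[
\mathcal J=\{j:\ L^{\varepsilon_0}\le2^j\le L^{1/2},\ 2^j/b\text{ is a contact scale}\}
\]
has at least $c\log L$ elements. Let $0<\varepsilon<(\gamma'-\gamma)/2$; it will be fixed last.

\emph{Influences.} For $z=(y,k)\in B_L\times\Z$ let $\xi_z=\omega_y(k+1)-\omega_y(k)$. These standard Gaussian variables are independent of each other and of the remaining Brownian bridges. Raising $\xi_z$ raises $\eta(y,h)$, and only for $|h-k|\le2$. The event $\mathcal A=\{X_L\le t\}$ is therefore, up to a null set, of the form $\{\xi_z\le T_z\}$, where $T_z\in[-\infty,\infty]$ does not depend on $\xi_z$. With $\phi$ and $\Phi$ the Gaussian density and distribution function, put
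\[
I_z=-\E[\xi_z1_{\mathcal A}]=\E\,\phi(T_z),\qquad
\frac{dQ_z}{d\Pb}=\frac{\phi(T_z)}{I_z\Phi(T_z)}\,1_{\mathcal A}\quad\text{if }I_z>0.
\]

On $\mathcal A\cap\{T_z<\infty\}$ we have $|U_L(y)-k|\le2$. Otherwise $U_L$ would stay pinned for every value of $\xi_z$, which means $T_z=\infty$. So under $Q_z$ the wall passes through $z$. The Mills ratio bound $\phi(T)/\Phi(T)\le1+\max(-T,0)$ gives
\begin{equation}
\frac{dQ_z}{d\Pb}\le\frac{1+|\xi_z|}{I_z},\qquad I_z\le2\,\Pb(|U_L(y)-k|\le2)^{1/2}.
\label{dens}
\end{equation}

Adding $s$ to all $\xi_{y,k}$, $k\in\Z$, adds the force $ps$ at $y$. By tilt symmetry this translates the law of $X_L$ by $psG_L(0,y)$, where $G_L$ is the Green function of $-\Delta$ in $B_L$. Differentiating in $s$ shows that $X_L$ has a density $f$ and that
\begin{equation}
\sum_kI_{y,k}=pG_L(0,y)f(t).
\label{sum}
\end{equation}
To justify this, shift only finitely many $\xi_{y,k}$ first. For $|s|\le1$ the shifted walls lie between those at forces $F_c\pm p$. By Eq.~(\ref{dens}) and Lemma 2(i), the series of derivatives therefore converges uniformly.

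By Chebyshev's inequality we can choose $t$ with $f(t)\ge1/(8w(L))$. Let $\mathcal Z$ be the set of $z$ with $y\in B_{L/2}$, $|k|\le L^\varepsilon W(L)$ and $I_z\ge L^{-5}$. By Eq.~(\ref{dens}) and Lemma 2(i), the other $z$ with $y\in B_{L/2}$ have total influence $o(1)$. Equation~(\ref{sum}) then gives
\begin{equation}
\sum_{z\in\mathcal Z}I_z\ge cL^2/w(L),\qquad|\mathcal Z|\le CL^{2+\varepsilon}W(L).
\label{total}
\end{equation}

\emph{The events $E_j$ are rare under $Q_z$.} Fix $z\in\mathcal Z$, translate it to the origin, and put $L'=\lfloor L/2\rfloor$. Write $\Ent$ for entropy relative to $\Pb$. By Eq.~(\ref{dens}),
\[
\Ent(Q_z)\le11\log L,\qquad Q_z(\cdot)\le2L^5\,\Pb(\cdot)^{1/2}.
\]
Hence, with $Q_z$-probability $1-o(1)$ uniformly in $z$, the translated wall $u$ satisfies
\[
|u(0)|\le2,\qquad\max|u|\le2L^\varepsilon W(L),\qquad\max|\Delta u|\le|F_c|+\log L.
\]
For $\ell=2^j$ with $j\in\mathcal J$, we have $D\ell^{-1/4}\ge cL^{\varepsilon_0/12}$ and $D(L'/\ell)^{\gamma'}\ge cL^{(\gamma'-\gamma)/2}W(L)$. So Eq.~(\ref{pass}) holds for all $j\in\mathcal J$. By Lemma 7, $E_j$ can then occur only if some test square for $j$, of level $i\le\log_2L$ with $|i-j|>m$, is not good.

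For $m\ge3$, such a square is one of the boundedly many squares $x+B_R$ of level $i$ with $R\ge8$ a power of two, $x\in\frac R8\Z^2$ and $|x|/16\le R\le|x|/2$. Let $N_i\ge1$ be the smallest number such that all of these are regular at all amplitudes above $N_iW(2^i)$. By Lemma 2(ii), every moment of $N_i$ is bounded uniformly in $i$. The $N_i$ within one residue class of $i$ modulo $4$ are independent.

By Eq.~(\ref{gauge}), if $\Lambda$ was chosen large, level $i$ can contain such a failing square for $j$ only when $N_i\ge2^{\sigma|i-j|}$. The number of such $j$ is at most
\[
n_i=\frac2\sigma\,(\log_2N_i)\,1\{N_i\ge2^{\sigma m}\}.
\]
Given $\lambda$, we can choose $m$ so large that $\E e^{\lambda n_i}\le2$ for all $i$. Apply the inequality $\E_QY\le\Ent(Q)+\log\E e^Y$ to each residue class. This gives
\[
\E_{Q_z}\sum_in_i\le C\lambda^{-1}\log L
\]
with an absolute constant $C$. Choose $\lambda$, and then $m$ with $2^{-m}\le\rho$, so that $\sum_{j\in\mathcal J}Q_z(E_j)\le q|\mathcal J|/8$ for large $L$.

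At least half of the $j\in\mathcal J$ now have $Q_z(E_j)\le q/4$, whereas $\Pb(E_j)\ge q/2$. By Pinsker's inequality, $Q_z$ restricted to the columns of $A_j$ has entropy at least $q^2/8$ for these $j$. Among them we select $c\log L$ indices whose annuli are disjoint.

\emph{The order of exploration.} Shift the dyadic grid of $\Z^2$ uniformly at random, up to a top level of side at least $4L$. In each dyadic square order the four children uniformly and independently. With any fixed order of the top squares, this orders the columns lexicographically, independently of the medium. Let $\mathcal F_y$ be generated by the columns preceding $y$.

With probability $1/4$, the dyadic square of side $2^{j+m+4}$ containing $y$ contains $y+A_j$. With conditional probability $4^{-(2m+5)}$, its subsquare of side $2^{j-m-1}$ containing $y$ comes last. In that case all of $y+A_j$ precedes $y$. Entropy relative to a product measure is superadditive over disjoint sets of columns. Averaging over the order, we get
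\begin{equation}
\E_{\rm order}\Ent(Q_z|_{\mathcal F_y})\ge\kappa\log L\qquad(z\in\mathcal Z),
\label{gain}
\end{equation}
where $\kappa>0$ does not depend on $z$, $L$ or $\varepsilon$.

For a fixed order, expand $1_{\mathcal A}$ in martingale increments, one for each column. Bessel's inequality for the orthonormal variables $\xi_{y,k}$ gives
\[
1\ge\operatorname{Var}1_{\mathcal A}\ge\sum_{z\in\mathcal Z}\E\bigl(\E[\xi_z1_{\mathcal A}\mid\mathcal F_y]^2\bigr)
\ge\sum_{z\in\mathcal Z}I_z^2\exp\Ent(Q_z|_{\mathcal F_y}).
\]
For the last step, note that $Y=-\E[\xi_z1_{\mathcal A}\mid\mathcal F_y]/I_z$ is the density of $Q_z$ on $\mathcal F_y$, and that $\E Y^2\ge\exp\E[Y\log Y]$ by Jensen's inequality.

Average over the order. Jensen's inequality, Eq.~(\ref{gain}), the Cauchy--Schwarz inequality and Eq.~(\ref{total}) give
\[
1\ge L^\kappa\,\frac{\bigl(\sum_{\mathcal Z}I_z\bigr)^2}{|\mathcal Z|}\ge\frac{c\,L^{2+\kappa-\varepsilon}}{w(L)^2W(L)}.
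\]
With $\varepsilon\le\kappa/2$ this yields $W(L)\ge cL^{2/3+\kappa/6}$. By the definition of $W$,
\[
\limsup_{L\to\infty}\frac{\log w(L)}{\log L}\ge\frac23+\frac\kappa6,
\]
which proves (c).

For (b), suppose $\alpha\le2/3$. Potter's bound \cite{BGT} states that $s(L)/s(\ell)\le C_\delta(L/\ell)^\delta$ for every $\delta>0$ and all large $\ell\le L$. This gives Eq.~(\ref{hyp}), and (c) contradicts $\log w(L)/\log L\to\alpha$.

For (a), suppose $w(L)\le CL^{2/3}$. Then $CL^{2/3}$ is a gauge, and Lemma 4 gives $w(L)\ge cL^{2/3}$. This contradicts (b). \qed

\paragraph{Comparison with other work.}
Simulations such as those of Ref.~\cite{JU} use the spatial width, the root mean square deviation of the wall from its mean height. In case (b) with $\alpha<1$ we have $W\asymp w$, and the width of $U_L$ at $F_c$ is comparable to $w(L)$. The upper bound is Lemma 2(i). For the lower bound, the Paley--Zygmund inequality shows that with probability at least $c$ both $|X_L|\ge cw(L)$ and $\|U_L\|\le Cw(L)$. A fixed fraction of the sites near the centre then differ by $cw(L)$ from a fixed fraction near the boundary.

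The theorem excludes the value $\alpha=(5-d)/3$ proposed for Eq.~(\ref{ew}) in Refs.~\cite{NF,JU}, even with logarithmic corrections. It confirms the sign of the deviation found in Refs.~\cite{Le,LWC,RHK,SW}. There is no conflict with the ground state result of Ref.~\cite{DEP}, because the proof relies on the driven wall being the \emph{first} pinned surface. This is what rules out the barrier in Lemma 7, and it is why every influential variable lies on the wall.

Several questions remain open. The gain $\kappa$ comes from compactness and is not explicit, so the theorem does not decide between the measured numbers $0.68$ and $0.75$. We have not proved that the exponent exists; part (a) needs no assumption, but the gain of a full power uses Eq.~(\ref{hyp}). The argument says nothing about the dynamic exponent. Finally, it uses the exact tilt symmetry of Eq.~(\ref{ew}), so it carries over to the soft-spin magnet only if that model belongs to the EW class. For the closely related random-field Ising wall, Clemmer and Robbins \cite{CR} measure an exponent near $0.85$, which is also well above $2/3$.

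\end{document}
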